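# A Subexponential Algorithm for P-Matrix Linear Complementarity Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomized algorithm is given that solves every P-matrix linear complementarity problem (LCP) of dimension $n$ and bit length $L$ in expected time $L^{O(1)}\,2^{O(\sqrt{n\log L})}$. To our knowledge, all previously published bounds for this problem are exponential in $n$. The algorithm is based on an antisymmetry property of the Cottle-Dantzig method: if the major iteration for index $i$ pivots on index $k$, then the major iteration for $k$ that ends at the same solution does not pivot on $i$. Major iterations may be exponentially long, but most of them leave many indices untouched, and these can be replaced by recursive calls on smaller problems. For an arbitrary matrix, the algorithm finds a solution or a non-positive principal minor. The same time bound is obtained for LCPs with sufficient matrices, independently of their handicap.

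## 1 Introduction

Given an $n\times n$ matrix $M$ and a vector $q$, the linear complementarity problem asks for vectors $z,w\ge 0$ with $w=Mz+q$ and $z^{T}w=0$. There is a unique solution for every $q$ exactly when $M$ is a P-matrix, meaning that all of its principal minors are positive [5]. The complexity of finding this solution, a problem known as the P-LCP, has been open for decades. Megiddo [20] showed that it is not NP-hard unless NP = co-NP. Its total version, which asks for a solution or a non-positive principal minor, was one of the first problems placed in PPAD [22], and it lies in the subclass UEOPL [8].

Parity, average-reward, discounted, and simple stochastic games all reduce to the P-LCP [12, 14]. Fearnley, Jurdziński, and Savani [9] showed that Lemke's algorithm and the Cottle-Dantzig algorithm [4] can take exponential time even on the LCPs that come from games. They asked whether it would help to randomize the free choices in these algorithms, such as the order in which the Cottle-Dantzig algorithm processes the indices. Polynomial-time algorithms for the games have recently been announced [21, 7, 3]. These rely on the Bellman operator being a contraction in the maximum norm, and no such structure is known for general P-matrices.

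For the general P-LCP, the best published bounds that we know of are exponential. The problem reduces to finding the sink of a unique sink orientation of the cube [23], which gives a deterministic algorithm with $O(1.61^n)$ steps [24]. A randomized algorithm with $O(1.4143^n)$ expected steps is given in [8]. Interior point methods take time polynomial in $L$ and a parameter $\kappa$ called the handicap [16]. E.-Nagy and Végh [6] replaced $\kappa$ by its best value under row scaling, and Ma, Végh, and Vladu [18] reduced the dependence to $\sqrt{\kappa}$, but the handicap can be exponential in $n$. The subexponential Random-Facet algorithm of Kalai [15] and Matoušek, Sharir, and Welzl [19] applies to games [17] and to acyclic unique sink orientations [11, 13]. Its analysis needs acyclicity, which fails for P-LCPs already in dimension three [23].

Our first contribution is a property that can take the place of acyclicity. Any index can be the last one processed by the Cottle-Dantzig algorithm, and each choice gives a path that ends at the solution. We show that the relation "the path for $i$ pivots on $k$" is antisymmetric. Hence fewer than $2h$ of these paths pivot on more than $n-h$ distinct indices, however long the paths are.

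Our second contribution is an algorithm for the P-LCP with expected running time
$$L^{O(1)}\cdot 2^{O(\sqrt{n\log L})},$$
which is $2^{O(\sqrt{n\log n})}$ when the entries have polynomially many bits (Theorem 11). It processes indices in a random order, but it does not follow the resulting paths. It uses bisection to discover indices on which a path pivots, and it reaches the end of the path by solving LCPs on those indices alone. The algorithm solves the total version of the problem. It also extends to sufficient matrices, which are precisely the matrices of finite handicap (Theorem 13).

Several ingredients come from earlier work. Removing random constraints and then restoring them is the scheme of [15, 19], and growing a working set on demand is in the spirit of Clarkson [2]. The antisymmetry property is derived from the sign-reversal characterization of P-matrices [10]. Its analogue for the endpoints of the paths is a special case of the outmap condition of Szabó and Welzl [24]. Fixing one table of random choices for all subproblems is Adleman's argument [1].

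We do not obtain a polynomial bound, and our bound depends on the bit length as well as the dimension. We also make no claim about the number of pivots made by the unmodified Cottle-Dantzig algorithm under a random order.

## 2 Preliminaries

By clearing denominators, we may assume that $M$ and $q$ are integral. Let $L$ be the sum of $1+\lceil\log_2(1+|a|)\rceil$ over all entries $a$ of $M$ and $q$. Then $L\ge n^2+n$, and every minor of the matrix $(I\mid -M\mid q)$ has absolute value at most $2^L$. Unless stated otherwise, we do not assume that $M$ is a P-matrix.

A *point* is a pair $x=(z,w)$ with $w=Mz+q$, and we write $z_j(x)$ and $w_j(x)$ for its coordinates. A point is *complementary at* $j$ if $z_j\ge0$, $w_j\ge 0$, and $z_jw_j=0$.

**Definition 1 (Clash).** *Two points $(z,w)$ and $(z',w')$ clash if they are distinct and, for every index $j$,*
$$(z_j-z'_j)(w_j-w'_j)\le 0. \tag{1}$$

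Inequality (1) holds at $j$ if the points agree on $z_j$ or on $w_j$. It also holds if both are complementary at $j$, because the product is then $-z_jw'_j-z'_jw_j$. The following constructive form of a theorem of Fiedler and Pták [10] shows that clashes do not occur for P-matrices.

**Proposition 2.** *Given two rational points that clash, a non-positive principal minor of $M$ can be found in polynomial time.*

A *basis* selects one variable from each pair $\{z_j,w_j\}$ to be *prescribed*. The *minor* of the basis is $\det M_{SS}$, where $S$ is the set of indices for which $w_j$ is prescribed. The empty determinant is $1$. If the minor is non-zero, then any values $a_1,\dots,a_n$ of the prescribed variables determine a unique point. By Cramer's rule, each coordinate of this point has the form
$$\frac{c_0+c_1a_1+\dots+c_na_n}{\det M_{SS}},\qquad c_j\in\mathbb Z,\quad |c_j|\le 2^L, \tag{2}$$
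where the coefficients $c_j$ do not depend on the values $a_j$.

**Definition 3 (Subproblem).** *A subproblem $P$ consists of a set $F(P)$ of free indices and, for each other index $j$, a pin, which is an equation $z_j=a_j$ or $w_j=a_j$. The size of $P$ is $|F(P)|$. A solution of $P$ is a point that satisfies all pins and is complementary at every free index.*

The original LCP is the subproblem with no pins. For a free index $i$, we write $P[z_i=t]$ and $P[w_i=t]$ for the subproblems obtained by pinning $i$. Any two distinct solutions of one subproblem clash. The *basis of a solution* of $P$ prescribes the pinned variables and, for each free index $j$, it prescribes $z_j$ if $z_j=0$ and $w_j$ otherwise.

To control bit lengths, let $\Gamma=8^L$. A subproblem with $p$ pins is *admissible* if every pinned value is an integer multiple of $\Gamma^{-p}$ in $[0,\Gamma^p]$. Adding a pin with value $0$ preserves admissibility.

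We will define two mutually recursive procedures, Solve and Release. When either of them finds a clash or a non-positive minor it *stops*, which means that the entire computation ends and outputs a non-positive principal minor. The minor of a basis is always checked before the basis is used, and Solve checks the basis of each solution before returning it. By (2), the solutions returned for admissible subproblems have polynomial bit length.

## 3 Shortcutting A Major Iteration

Let $Q$ be a subproblem with free set $F$, let $i\in F$, and let $x$ be a solution of $Q[z_i=0]$. If $w_i(x)\ge0$, then $x$ solves $Q$. Otherwise the Cottle-Dantzig algorithm performs a major iteration: it raises $z_i$, keeping the other free indices complementary, until $w_i$ reaches $0$. A pivot on another index $k$ occurs at a point where both $z_k$ and $w_k$ vanish. The next definition describes such points without referring to the path.

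**Definition 4 (Corner).** *Let $i$ and $k$ be distinct free indices of $Q$. An $(i,k)$-corner of $Q$ is a point that satisfies the pins of $Q$, is complementary at every free index other than $i$, and has*
$$z_k=w_k=0,\qquad z_i\ge 0\ge w_i,\qquad (z_i,w_i)\ne(0,0).$$

We can now state the antisymmetry property.

**Proposition 5.** *Every $(i,k)$-corner of $Q$ clashes with every $(k,i)$-corner of $Q$.*

For a P-matrix, it follows that only a few indices can have corners with nearly all of the others.

**Proposition 6.** *Let $Q$ have size at most $m$, and let $h\ge1$. Suppose that for each of $2h$ distinct free indices $i$ we have $(i,k)$-corners of $Q$ for at least $m-h+1$ distinct indices $k$. Then two of these corners clash.*

Our next task is to complete a major iteration quickly when it involves few indices, without knowing which indices these are. For each $j\in F\setminus\{i\}$, let $\alpha_j$ denote the variable $z_j$ if $z_j(x)=0$, and the variable $w_j$ otherwise. Let $\beta_j$ denote the other variable of the pair. Thus $\alpha_j=0$ and $\beta_j\ge0$ at $x$.

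We maintain the set $K$ of indices for which a corner has been found, and we guess that no other index needs to pivot. Let $Q_K$ be obtained from $Q$ by adding the pins $\alpha_j=0$ for all $j\in F\setminus(K\cup\{i\})$. Call a point *safe* if $\beta_j\ge 0$ for all of these $j$. The point $x$ is a safe solution of $Q_K[z_i=0]$.

We test the guess by recursively computing a solution $e$ of $Q_K[w_i=0]$, which has size $|K|$. Unless there is a clash, we have $z_i(e)>0$. If $e$ is safe, then it solves $Q$.

If $e$ is unsafe, then we cannot simply add a violated index to $K$. The violation may be a side effect of another wrong pin, and Proposition 6 only limits indices that have corners. We therefore bisect on the value of $z_i$ to locate a change from safe to unsafe. There may be many such changes, and any one of them will do.

**Proposition 7.** *Let $Q$ be admissible, let $w_i(x)<0$, and let $e$ be an unsafe solution of $Q_K[w_i=0]$ with $z_i(e)>0$. There is a deterministic procedure that either stops or finds an $(i,k)$-corner of $Q$ with $k\notin K$. It takes polynomial time, apart from at most $6nL$ calls to Solve on admissible subproblems of size $|K|$.*

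Algorithm 1 repeats this step. It is given a budget $b$, and it gives up when it would need a recursive call of size greater than $b$.

**Algorithm 1** Release($Q,i,x,b$)

```
if w_i(x) ≥ 0 then return x
K := ∅
while |K| ≤ b do
    e := Solve(Q_K[w_i = 0])
    if z_i(e) ≤ 0 then stop              (x and e clash)
    if e is safe then return e
    find an (i,k)-corner with k ∉ K, using Proposition 7
    record the corner;  K := K ∪ {k}
end while
give up, and report the recorded corners
```

**Proposition 8.** *Let $Q$ be admissible and let $x$ solve $Q[z_i=0]$. Algorithm 1 takes polynomial time, apart from at most $7L^2$ calls to Solve on admissible subproblems of size at most $b$. Unless the computation ends during its execution, it either returns a solution of $Q$ or gives up with $(i,k)$-corners of $Q$ for $b+1$ distinct indices $k$.*

## 4 The Subexponential Algorithm

To solve a subproblem of size $m$, we pin $z_i=0$ for $h$ random indices and solve the result recursively. We then release these pins one at a time, each with budget $m-h$. For a P-matrix, Proposition 6 implies that a random release exceeds its budget with probability $O(h/m)$, so the whole attempt succeeds with probability $2^{-O(h^2/m)}$. When $h$ is about $\sqrt{m\log L}$, polynomially many attempts suffice, and every recursive call is smaller by at least $h$.

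We use the parameters
$$\lambda=\lceil\log_2L\rceil,\qquad h_m=\lceil\sqrt{m\lambda}\,\rceil,\qquad N=10L^2\,2^{7\lambda}.$$
All random choices are made at the start of a run. For each $m$ with $100\lambda\le m\le n$, we draw a table $\mathcal T_m$ of $N$ sequences. Each is an independent, uniformly random sequence of $h_m$ distinct elements of $\{1,\dots,m\}$. In a subproblem of size $m$, the element $r$ stands for the $r$-th smallest free index. Once the tables are drawn, the run is deterministic.

The procedure is shown as Algorithm 2. If every attempt gives up, then it performs an *audit*, which looks for evidence that $M$ is not a P-matrix. The instruction **fail** ends the entire run without an answer.

**Algorithm 2** Solve($P$)

```
m := |F(P)|
if m = 0 then return the point determined by the pins
if m < 100λ then
    i := the least free index
    x := Solve(P[z_i = 0]);  if w_i(x) ≥ 0 then return x
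    e := Solve(P[w_i = 0]);  if z_i(e) ≥ 0 then return e
    stop                                 (x and e clash)
end if
h := h_m

for each sequence (i_1, ..., i_h) in T_m do          (attempts)
    P_0 := P;  P_j := P_{j-1}[z_{i_j} = 0] for j = 1, ..., h
    x := Solve(P_h)
    for j := h down to 1 do
        run Release(P_{j-1}, i_j, x, m-h)
        if it gives up then
            record (P_{j-1}, i_j, x) and go to the next sequence
        x := the point that it returned
    end for
    return x
end for

for each recorded triple (Q, i*, x) do               (audit)
    for each i in F(Q) do
        x^i := Solve(Q[z_i = 0])
        run Release(Q, i, x^i, m-h), keeping any reported corners
    end for
    if x ≠ x^{i*}, or two of these corners clash, then stop
end for
fail
```

An audit makes calls of size up to $m-1$, but an invocation that begins an audit never returns. For this reason audits add only a polynomial factor to the running time.

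**Proposition 9.** *For every choice of tables, a run of Algorithm 2 on the original LCP takes time $L^{O(1)}2^{O(\sqrt{n\log L})}$. It returns a solution, outputs a non-positive principal minor, or fails.*

**Proposition 10.** *For every $M$ and $q$, a run fails with probability less than $1/2$.*

If a run fails, then we start again with fresh tables. The expected number of runs is less than two, which gives our main result.

**Theorem 11.** *There is a Las Vegas algorithm that, given any $M$ and $q$, finds a solution of the LCP or a non-positive principal minor of $M$ in expected time $L^{O(1)}2^{O(\sqrt{n\log L})}$. In particular, it solves every P-matrix LCP within this bound.*

## 5 Sufficient Matrices

Sufficient matrices include both the P-matrices and the positive semidefinite matrices. An LCP with a sufficient matrix may have many solutions, or none. We need only the following characterization.

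**Theorem 12 ([25, 16]).** *A matrix $M$ is sufficient if and only if there is a $\kappa\ge0$ such that every vector $v$ satisfies*
$$\sum_j v_j(Mv)_j+4\kappa\sum_j\max\{0,\,v_j(Mv)_j\}\ \ge\ 0. \tag{3}$$
*If $M$ is sufficient, then $M+\varepsilon I$ is a P-matrix for every $\varepsilon>0$.*

The least such $\kappa$ is the handicap. We use the standard regularization $M+\varepsilon I$ to find a basis, and we then recover a solution by linear programming. The argument needs the handicap to be finite, but it needs no bound on its value.

**Theorem 13.** *There is a Las Vegas algorithm that, given a sufficient matrix $M$ and a vector $q$, solves the LCP or correctly reports that it has no solution, in expected time $L^{O(1)}2^{O(\sqrt{n\log L})}$.*

## 6 Future Work

The main open question is still whether the P-LCP can be solved in polynomial, or even quasi-polynomial, time. The square root in our bound arises because $h$ random pins must avoid about $2h$ expensive indices. An efficient way to choose a linear number of pins that are all cheap to release would give a quasi-polynomial algorithm.

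For P-matrices, the dependence on the bit length is due to the bisection in Proposition 7. A combinatorial method for finding corners with polynomially many recursive calls would give a strongly subexponential algorithm. It would also be interesting to construct the tables deterministically.

## References

1. L. Adleman. Two theorems on random polynomial time. *FOCS*, 1978.
2. K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM* 42, 1995.
3. C. Comin. Explicit strongly polynomial bounds for mean-payoff and parity games. arXiv:2612.09645, 2026.
4. R. W. Cottle and G. B. Dantzig. Complementary pivot theory of mathematical programming. *Linear Algebra Appl.* 1, 1968.
5. R. W. Cottle, J.-S. Pang, and R. E. Stone. *The Linear Complementarity Problem*. Academic Press, 1992.
6. M. E.-Nagy and L. A. Végh. Handicap reduction for linear complementarity problems. arXiv:2605.10701, 2026.
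7. J. Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.
8. J. Fearnley, S. Gordon, R. Mehta, and R. Savani. Unique end of potential line. *J. Comput. Syst. Sci.* 114, 2020.
9. J. Fearnley, M. Jurdziński, and R. Savani. Linear complementarity algorithms for infinite games. arXiv:0909.5653, 2009.
10. M. Fiedler and V. Pták. On matrices with non-positive off-diagonal elements and positive principal minors. *Czechoslovak Math. J.* 12, 1962.
11. B. Gärtner. The Random-Facet simplex algorithm on combinatorial cubes. *Random Struct. Algorithms* 20, 2002.
12. B. Gärtner and L. Rüst. Simple stochastic games and P-matrix generalized linear complementarity problems. *FCT*, 2005.
13. T. D. Hansen and U. Zwick. An improved randomized algorithm for finding sinks of acyclic unique sink orientations of the binary hypercube. arXiv:2610.22546, 2026.
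14. M. Jurdziński and R. Savani. A simple P-matrix linear complementarity problem for discounted games. *CiE*, 2008.
15. G. Kalai. A subexponential randomized simplex algorithm. *STOC*, 1992.
16. M. Kojima, N. Megiddo, T. Noma, and A. Yoshise. *A Unified Approach to Interior Point Algorithms for Linear Complementarity Problems*. LNCS 538, 1991.
17. W. Ludwig. A subexponential randomized algorithm for the simple stochastic game problem. *Inf. Comput.* 117, 1995.
18. H. Ma, L. A. Végh, and A. Vladu. Newton steps are faster for linear complementarity problems. arXiv:2611.07815, 2026.
19. J. Matoušek, M. Sharir, and E. Welzl. A subexponential bound for linear programming. *Algorithmica* 16, 1996.
20. N. Megiddo. A note on the complexity of P-matrix LCP and computing an equilibrium. IBM Research Report, 1988.
21. OpenAI. Strongly polynomial linear programming. Preprint, 2026.
22. C. H. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. *J. Comput. Syst. Sci.* 48, 1994.
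23. A. Stickney and L. Watson. Digraph models of Bard-type algorithms for the linear complementarity problem. *Math. Oper. Res.* 3, 1978.
24. T. Szabó and E. Welzl. Unique sink orientations of cubes. *FOCS*, 2001.
25. H. Väliaho. $P_*$-matrices are just sufficient. *Linear Algebra Appl.* 239, 1996.

## A Proofs for Section 2

### A.1 Proof of Proposition 2

*Proof.* Let $v=z-z'$. The points are distinct and $w-w'=Mv$, so $v\neq0$. Let $S$ be the support of $v$, and for $j\in S$ put $d_j=-(Mv)_j/v_j$. By (1) we have $d\ge0$. Moreover $(M_{SS}+\operatorname{diag}d)\,v_S=0$.

We maintain the invariant that $d\ge0$ and $\det(M_{SS}+\operatorname{diag}d)\le0$. Suppose that some $d_j$ is positive. The determinant equals $A+d_jB$, where $A$ is the determinant obtained by setting $d_j$ to $0$, and $B$ is the determinant obtained by deleting $j$ from $S$. At least one of $A$ and $B$ is non-positive, and we make the corresponding change. After at most $n$ changes we have $d=0$ and $\det M_{SS}\le0$. The set $S$ is non-empty because the empty determinant is $1$. □

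## B Proofs for Section 3

### B.1 Proof of Proposition 5

*Proof.* Let $c$ be an $(i,k)$-corner and let $c'$ be a $(k,i)$-corner. Both variables of index $i$ vanish at $c'$, and they do not both vanish at $c$, so the points are distinct.

The product in (1) is $z_i(c)w_i(c)\le0$ at index $i$, and it is $z_k(c')w_k(c')\le0$ at index $k$. At every other free index both points are complementary. At every pinned index they agree on the pinned variable. Hence (1) holds at all indices. □

### B.2 Proof of Proposition 6

*Proof.* Let $X$ be the set of $2h$ indices. Each $i\in X$ lacks a corner for at most $(m-1)-(m-h+1)=h-2$ of the other free indices. It therefore has an $(i,k)$-corner for at least $(2h-1)-(h-2)=h+1$ indices $k\in X$.

This gives at least $2h(h+1)$ ordered pairs, while $X$ contains only $h(2h-1)$ unordered pairs. Some pair occurs in both orders, and Proposition 5 applies. □

### B.3 Proof of Proposition 7

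*Proof.* Let $p\le n-1$ be the number of pins of $Q$. Put $\theta=z_i(e)$ and $\delta=\Gamma^{-(p+1)}$. Every value prescribed in the basis of $e$ is either $0$ or a pinned value of $Q$, so (2) gives
$$0<\theta\le 2^L(1+n\Gamma^p)\le\Gamma^{p+1}.$$

*Bisection.* Consider the grid that consists of $\theta$ and the multiples of $\delta$ in $[0,\theta)$. Put $y(0)=x$ and $y(\theta)=e$. For any other grid value $t$, put $y(t)=\mathrm{Solve}(Q_K[z_i=t])$. This subproblem has size $|K|$, and it is admissible because it has at least $p+1$ pins. In every case, $y(t)$ solves $Q_K[z_i=t]$.

The point $y(0)$ is safe and $y(\theta)$ is unsafe. The grid has at most $\Gamma^{2(p+1)}\le2^{6nL}$ intervals. With at most $6nL$ calls, binary search therefore finds consecutive grid values $t^-<t^+$ such that $y(t^-)$ is safe and $y(t^+)$ is unsafe. Let $k$ be the least index in $F\setminus(K\cup\{i\})$ with $\beta_k<0$ at $y(t^+)$.

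*Two lines.* Take the basis of $y(t^-)$ as a solution of $Q_K[z_i=t^-]$, and stop if its minor is not positive. Let $u(t)$ be the point that this basis determines when $z_i$ is prescribed to be $t$ and the other prescribed values are unchanged. Define $v(t)$ in the same way from $y(t^+)$.

By (2), each coordinate of $u$ or $v$ is a constant multiple of a function $c+c't$, where $c\in\Gamma^{-p}\mathbb Z$, $c'\in\mathbb Z$, and $|c'|\le2^L$. Call a number *critical* if it is the root of a non-constant coordinate of $u$ or $v$. Two distinct critical numbers differ by at least $\Gamma^{-p}4^{-L}>\delta$. Hence $[t^-,t^+]$ contains at most one of them. Let $\tau$ be this number if it exists, and let $\tau=t^-$ otherwise.

For every coordinate $f$ of $u$ or $v$, and every $t\in[t^-,t^+]$, we have
$$f(t)\ge0\ \Rightarrow\ f(\tau)\ge0,\qquad f(t)\le0\ \Rightarrow\ f(\tau)\le0. \tag{4}$$
Indeed, if either implication failed, then $f$ would be non-constant and would have a root in $[t^-,t^+]$ other than $\tau$.

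*The corner.* The prescribed variable of each index in $K$ is zero along both lines. Applying (4) to $u$ at $t^-$ shows that $u(\tau)$ is a safe solution of $Q_K[z_i=\tau]$. Applying it to $v$ at $t^+$ shows that $v(\tau)$ is a solution of the same subproblem with $\beta_k\le0$. If these two points differ, then they clash and we stop.

Otherwise, let $y$ be their common value. It satisfies the pins of $Q$. Since it is safe, it is complementary at every index of $F\setminus\{i\}$. It has $\alpha_k=\beta_k=0$ and $z_i(y)=\tau\ge0$. There are two remaining conditions to check.

- If $w_i(y)>0$, then $y$ clashes with $e$. The points are distinct because $w_i(e)=0$, and the product at $i$ is $(\tau-\theta)\,w_i(y)\le0$. Both points satisfy the pins of $Q_K$ and are complementary on $K$.
- If $z_i(y)=w_i(y)=0$, then $y$ clashes with $x$. Both solve $Q[z_i=0]$, and they are distinct because $w_i(x)<0$.

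In either case we stop. If neither case occurs, then $y$ is an $(i,k)$-corner of $Q$. All numbers involved have polynomial bit length. □

### B.4 Proof of Proposition 8

*Proof.* If $w_i(x)\ge0$, then $x$ is complementary at $i$ and solves $Q$. Assume that $w_i(x)<0$.

Both $x$ and $e$ satisfy the pins of $Q_K$ and are complementary on $K$, and they differ in $w_i$. If $z_i(e)\le0$, then their product at $i$ is $z_i(e)\cdot(-w_i(x))\le0$, so they clash. If $z_i(e)>0$ and $e$ is safe, then $e$ is complementary at every index of $F$ and solves $Q$. In the remaining case Proposition 7 applies.

Each completed iteration adds a new index to $K$ and records a corner for it. The procedure gives up only when $|K|=b+1$, and every recursive call has size $|K|\le b$. There are at most $n$ iterations, each with at most $6nL+1$ calls. The total is at most $7n^2L\le7L^2$. □

## C Proofs for Section 4

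### C.1 Proof of Proposition 9

*Proof.* Every recursive call is made on an admissible subproblem of smaller size. By induction on the size and Proposition 8, any point returned by $\mathrm{Solve}(P)$ solves $P$.

Each stop is justified. In the case $m<100\lambda$, the points $x$ and $e$ have product $(-z_i(e))\,w_i(x)<0$ at $i$, and they satisfy (1) at every other index. In the audit, $x$ and $x^{i^*}$ solve the same subproblem, so they clash if they differ. Proposition 2 converts each clash into a non-positive principal minor.

For the running time, regard the calls to Solve made through Release as children of the enclosing invocation of Solve. Since $N=L^{O(1)}$, there is a bound $C=L^{O(1)}$ on both the number of children of an invocation and the other work that it performs.

Consider an invocation that returns. It has not begun an audit, and all of its children have returned. If its size is $m\ge100\lambda$, then each child has size at most $m-h_m$, and
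$$\sqrt{m-h_m}\ \le\ \sqrt m-\frac{h_m}{2\sqrt m}\ \le\ \sqrt m-\frac{\sqrt\lambda}{2}.$$
Each branch of its recursion tree therefore contains at most $2\sqrt{n/\lambda}+1$ invocations of size at least $100\lambda$. An invocation of smaller size has a binary recursion tree with at most $2^{100\lambda}=L^{O(1)}$ nodes. Hence every invocation that returns takes time at most
$$S=L^{O(1)}\,C^{\,2\sqrt{n/\lambda}+1}=L^{O(1)}\,2^{O(\sqrt{n\log L})}.$$

The invocations that do not return are those on the stack when the run stops or fails. Their sizes are distinct, so there are at most $n+1$ of them. Each has at most $C$ children that return. The whole run therefore takes time $O(nCS)$. □

### C.2 Proof of Proposition 10

*Proof.* Fix an admissible subproblem $P$ of size $m\ge100\lambda$, and put $h=h_m$. Condition on the tables $\mathcal T_{m'}$ with $m'<m$. This determines the behaviour of Solve on every admissible subproblem of size less than $m$, and the behaviour of Release with budget $m-h$. The table $\mathcal T_m$ is independent of this conditioning.

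Let $Q$ be an admissible subproblem of size at most $m$. Call a free index $i$ *bad for* $Q$ if $\mathrm{Solve}(Q[z_i=0])$ returns a point $x^i$ and $\mathrm{Release}(Q,i,x^i,m-h)$ gives up. Call $Q$ *crowded* if it has at least $2h$ bad indices. A sequence $(i_1,\dots,i_h)$ defines subproblems $P_0,\dots,P_h$ as in Algorithm 2. Call the sequence *good* if, for every $j$, either $P_{j-1}$ is crowded or $i_j$ is not bad for $P_{j-1}$.

*A good sequence prevents failure.* Suppose that $\mathcal T_m$ contains a good sequence and that $\mathrm{Solve}(P)$ reaches its own **fail** instruction. The attempt for the good sequence gave up, and it recorded a triple $(Q,i^*,x)$ with $Q=P_{j-1}$ and $i^*=i_j$ for some $j$. The audit of this triple finished without stopping, so $x=x^{i^*}$.

Release is deterministic, so it also gives up when started from $x^{i^*}$. Thus $i^*$ is bad for $Q$, and since the sequence is good, $Q$ is crowded. By Proposition 8, the audit collected $m-h+1$ corners for each of at least $2h$ indices. By Proposition 6, two of these corners clash. The audit would then have stopped, which is a contradiction.

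*Good sequences are common.* Since $m\ge100\lambda$, we have $10\le\sqrt{m\lambda}\le m/10$. It follows that $h\le1.1\sqrt{m\lambda}\le m/5$. Reveal a random sequence one entry at a time. The entries $i_1,\dots,i_{j-1}$ determine $P_{j-1}$, and $i_j$ is uniform among its free indices, of which there are more than $m-h$. The condition for $j$ holds automatically if $P_{j-1}$ is crowded. Otherwise it is violated with probability at most
$$\frac{2h}{m-h}\le\frac{5h}{2m}\le\frac12 .$$
Using $1-s\ge4^{-s}$ for $0\le s\le1/2$, the sequence is good with probability at least
$$\Big(1-\frac{5h}{2m}\Big)^{h}\ \ge\ 2^{-5h^2/m}\ \ge\ 2^{-7\lambda}.$$
The probability that $\mathcal T_m$ contains no good sequence for $P$ is therefore at most $(1-2^{-7\lambda})^N\le e^{-10L^2}$. This holds for every choice of the smaller tables, and hence it holds unconditionally.

*Union bound.* Each pinned value of an admissible subproblem is a multiple of $\Gamma^{-n}$ in $[0,\Gamma^n]$. The number of admissible subproblems is thus at most
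$$\big(1+2(\Gamma^{2n}+1)\big)^n\le 2^{2n+6n^2L}\le2^{8L^2}.$$
A run fails only if some invocation reaches its own **fail** instruction. This has probability at most $2^{8L^2}e^{-10L^2}<1/2$. □

## D Proofs for Section 5

### D.1 Proof of Theorem 13

*Proof.* Let $\varepsilon_0=8^{-L}$. By Theorem 12, $M+\varepsilon_0I$ is a P-matrix. After clearing denominators, the LCP with data $(M+\varepsilon_0I,q)$ has bit length $O(L^2)$, so Theorem 11 solves it within the stated bound. Take the basis of its solution, and let $S$ be the set of indices for which $w_j$ is prescribed. We use linear programming to test, in polynomial time, whether the system
$$w=Mz+q,\qquad z,w\ge0,\qquad w_j=0\ \ (j\in S),\qquad z_j=0\ \ (j\notin S) \tag{5}$$
is feasible. Every solution of (5) solves the original LCP. It remains to show that (5) is feasible whenever the original LCP has a solution $(z^*,w^*)$.

For $\varepsilon>0$, let $(z(\varepsilon),w(\varepsilon))$ be the point that the same basis determines for the matrix $M+\varepsilon I$, with all prescribed values equal to $0$. Each coordinate has the form $f(\varepsilon)/\det(M_{SS}+\varepsilon I)$, where the denominator is positive and $f$ is an integer polynomial. Expanding by columns shows that each coefficient of $f$ is a signed sum of at most $2^n$ minors of $(I\mid-M\mid q)$, so it has absolute value at most $4^L$.

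Since $4^L\varepsilon_0/(1-\varepsilon_0)<1$, either $f$ is identically zero or its lowest non-zero term determines its sign throughout $(0,\varepsilon_0]$. Hence $(z(\varepsilon),w(\varepsilon))$ is non-negative and complementary for all $\varepsilon\in(0,\varepsilon_0]$.

Fix such an $\varepsilon$, and write $z=z(\varepsilon)$ and $v=z-z^*$. Complementarity gives $v_j\,(w_j(\varepsilon)-w^*_j)\le0$, and we have $w(\varepsilon)-w^*=Mv+\varepsilon z$. Therefore
$$v_j(Mv)_j\ \le\ \varepsilon z_j(z^*_j-z_j)\ \le\ \varepsilon\,(z^*_j)^2/4 .$$
We use the first bound in the first sum of (3), and the second bound in the second sum. Dividing by $\varepsilon$ gives
$$\|z\|^2\le z^Tz^*+\kappa\|z^*\|^2 .$$
So $z(\varepsilon)$ stays bounded as $\varepsilon$ tends to $0$, and hence so does $w(\varepsilon)$. Any limit point of $(z(\varepsilon),w(\varepsilon))$ satisfies (5). □
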